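\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\def\reals{{\mathbb R}}
\def\eps{{\varepsilon}}
\def\U{{\cal U}}
\def\V{{\cal V}}
\def\tO{\widetilde O}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\head}[1]{\medskip\noindent{\bf #1}}

\title{Optimization problems on planar semi-algebraic objects:\\ The number of degrees of freedom does not matter}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the intersection graph of $n$ compact semi-algebraic sets of constant complexity in the plane has a biclique partition of size $O(n^{4/3+\eps})$, for any $\eps>0$, which can be constructed deterministically within the same time bound. The exponent does not depend on the shapes of the sets or on their number $t$ of degrees of freedom, and it is optimal for the size of the partition. The sets need not be convex, fat or in general position, and their coefficients are arbitrary real numbers. Semi-algebraic range searching gives the exponent $2t/(t+1)$, and the best published exponent that we know for disks is $3/2$.

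Consequently, for arbitrary planar objects of this kind, (i) generalized distance selection, (ii) reverse shortest paths and bipartite bottleneck matching, and (iii) off-line range searching all take $O(n^{4/3+\eps})$ expected time. Moreover, (iv) the optimization technique of Katz and Sharir applies to such objects with the running time that they obtain for distances between points.
\end{abstract}

\section{Introduction}

Katz and Sharir~\cite{KS} study optimization problems of the following kind. Each of $n$ geometric objects grows with a parameter $r$. A pair of objects becomes an edge of a graph $G(r)$ when $r$ reaches the \emph{critical value} of the pair, and we seek the least $r$ at which $G(r)$ has a given monotone property. Their bounds are governed by the number $t$ of real parameters that specify an object. They select the $k$'th smallest critical value in $O^*(n^{2t/(t+1)})$ time, where $O^*(\cdot)$ hides a factor $n^\eps$, for any $\eps>0$. With a suitable decision procedure of cost $D(n)$, they solve the optimization problem in $O^*(n^{2t/(3t-1)}D(n)^{(2t-2)/(3t-1)})$ time.

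For a concrete case, take distance selection in the plane. For points it costs $O^*(n^{4/3})$~\cite{AASS}. The bound of~\cite{KS} is $O^*(n^{3/2})$ for disks and $O^*(n^{5/3})$ for ellipses, and it approaches $n^2$ as the shapes become more elaborate. In this paper we show that, in the plane, all these objects can be handled at the cost of points.

A \emph{biclique partition} of a relation is a partition of its pairs into products $A_i\times B_i$. Its \emph{size} is $\sum_i(|A_i|+|B_i|)$. As is customary in this area, we use a real RAM on which semi-algebraic problems of constant size take constant time.

\begin{theorem}\label{th:main}
Given two collections of at most $n$ compact semi-algebraic sets of constant complexity in the plane, a biclique partition of their intersecting pairs, of size $O^*(n^{4/3})$, can be constructed deterministically in $O^*(n^{4/3})$ time. The same holds if each object is a tuple of $O(1)$ such sets and the relation is a fixed Boolean combination of intersection tests.
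\end{theorem}

The exponent of the size is optimal, since $n$ points and $n$ segments can have $\Omega(n^{4/3})$ incidences and no $K_{2,2}$. A smaller exponent for merely counting the pairs would be a polynomial improvement for Hopcroft's problem.

Several earlier results come close to this setting. Agarwal, Pellegrini and Sharir~\cite{APS} count intersections of circles in $O^*(n^{3/2})$ time. Sharir and Zahl~\cite{SZ} cut $n$ algebraic curves into $O^*(n^{3/2})$ pseudo-segments. Building on this, Chan, Cheng and Zheng~\cite{CCZ} count the intersection points of $n$ algebraic arcs in $O^*(n^{3/2})$ time. When one collection consists of points, Agarwal, Ezra and Sharir~\cite{AES} obtain the exponent $(7t-6)/(5t-4)$, which is $15/11$ for disks and tends to $7/5$.

Our proof has two parts. The first is combinatorial. It shows that any set of substantially more than $n^{4/3}$ pieces of $n$ algebraic curves has a large subset whose members behave like straight segments. We consider a configuration with as many near-tangencies as possible, and show that it must look alike at all scales. We can then confine one side of it to a small region of the parameter space at almost no loss. This turns that side into pseudo-lines, to which Dey's argument on convex chains~\cite{Dey,TT} applies. The use of self-similar extremal configurations is borrowed from work on the Kakeya problem~\cite{KLT,WZ}. The idea of paying once for a restriction that helps at later scales was suggested by Guth's proof in~\cite{Guth}.

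The second part is a primal-dual decomposition. Whenever one side of a subproblem behaves like pseudo-lines, we split it as efficiently as if it consisted of points, in the spirit of pseudo-line duality~\cite{AS}. The first part shows that this rarely fails. The decomposition is needed only to prove that a certain partition of constant size exists. The algorithm finds that partition by brute force and recurses, so it is simple, although its constants are enormous.

We obtain the following applications; details are given in Section~\ref{sec:app}.

\head{(i) Generalized distance selection.}
The $k$'th smallest critical value of $n$ growing planar objects, and in particular the $k$'th smallest distance between $n$ objects, can be found in $O^*(n^{4/3})$ expected time.

\head{(ii) Reverse shortest paths and bottleneck matchings.}
The least $r$ for which $G(r)$ has a path of at most $k$ edges between two given objects, or a perfect matching between two given halves of the input, can be found within the same bound.

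\head{(iii) Off-line range searching.}
A batch of $n$ semi-algebraic range queries on $n$ points in the plane can be answered in $O^*(n^{4/3})$ time.

\head{(iv) Problems with a fast decision procedure.}
For growing planar objects, the general bound of~\cite{KS} holds with $t$ replaced by $2$.

\section{The underlying machinery: Contacts, sorted pieces and covers}

An \emph{arc} is a continuous real function on a compact interval, taken from a fixed semi-algebraic family that is closed under adding constants. Constants may depend on this family. A \emph{slab} is a bounded open interval of the $x$-axis.

\subsection{Differences of algebraic functions}\label{sec:an}

An arc $f$ satisfies $P(x,f(x))=0$ for a squarefree polynomial $P(x,y)$ of bounded degree. Let $\Sigma(f)$ consist of the $O(1)$ complex zeros of the leading coefficient and the discriminant of $P$ with respect to $y$. We call $f$ \emph{regular over} a slab $J$ if it is defined on $J$ and no point of $\Sigma(f)$ has its real part in $J$. Then $f$ extends holomorphically to the vertical strip of $\mathbb C$ over $J$.

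Below, \emph{algebraic} means satisfying a nontrivial polynomial equation of bounded degree. The first lemma is a Bernstein-type inequality; compare~\cite{RY}.

\begin{lemma}\label{lem:growth}
Let $H\not\equiv0$ be algebraic and holomorphic on $\rho_1<|z|<\rho_2$, and put $M(r)=\max_{|z|=r}|H|$.

(a) If $\rho_1<r<\rho_2/2$, then $r\le|z|\le2r$ contains a concentric annulus of width $\Omega(r)$ on which $\max|H|=O(\min|H|)$.

(b) For a constant integer $k_0$, the function $\log M(r)$ is $k_0$-Lipschitz in $\log r$ on $2\rho_1<r<\rho_2/2$.
\end{lemma}
\begin{proof}
Write $\sum_ip_i(z)H^i=0$ with $p_0\not\equiv0$. Choose an annulus of width $\Omega(r)$ at distance $\Omega(r)$ from the roots of all nonzero $p_i$. On it $H\ne0$, and each $|p_i|$ is constant up to a bounded factor. At every point, two nonzero terms of the sum have comparable moduli, so $\log|H|$ is within $O(1)$ of one of $O(1)$ numbers. Since the annulus is connected, (a) follows.

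By Hadamard's theorem, $\log M$ is convex in $\log r$. By (a), its slope is bounded somewhere in $[r/2,r]$ and somewhere in $[r,2r]$. This gives (b).
\end{proof}

The same equation shows that, on any connected domain, an algebraic $H\not\equiv 0$ has $O(1)$ zeros, because they are zeros of $p_0$. Zeros are always counted with multiplicity.

Let $A\ge10$ be a constant, to be fixed in the next lemma. For each slab $J$ we fix a partition into \emph{Whitney intervals} $W$, with $|W|\le{\rm dist}(W,\partial J)/A$ and $|W|=\Omega({\rm dist}(W,\partial J))$. Let $D(W,\lambda)$ be the closed complex disk of radius $\lambda|W|$ about the midpoint of $W$. If $h$ has Taylor coefficients $a_i$ at that midpoint, its \emph{jet} is the vector $j_W(h)=(a_i|W|^i)_{0\le i\le k_0+1}$.

\begin{lemma}\label{lem:local}
(a) Let $H$ be algebraic, holomorphic and zero-free on $|z|<\rho$. On $|z|\le\rho/3$, the modulus $|H|$ is constant up to a bounded factor, $H'/H=O(1/\rho)$, and $H''/H=O(1/\rho^2)$.

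(b) Let $h,\hat h\not\equiv0$ be differences of arcs regular over $J$, and let $W$ be a Whitney interval of $J$. Their jets are nonzero. If the angle between the jets is below a suitable constant, then $\hat h$ has at least as many zeros in $D(W,2)$ as $h$ has in $D(W,1)$.

(c) The following holds if $A$ is large enough. Let $x_1\ne x_2$ be real, put $r=|x_1-x_2|$, and let arcs $f,g_1,g_2$ be holomorphic on $|z-x_1|\le Ar/2$. Suppose that on this disk $g_1-g_2$ has at most one zero, and $f-g_i=P_iU_i$ for $i=1,2$. Here $U_i$ is zero-free and positive on the real axis, and $P_i$ is monic of degree at least $2$, with all its roots within $2r/A$ of $x_i$. Then $g_1(x_1)>g_2(x_1)$ and $g_2(x_2)>g_1(x_2)$.
\end{lemma}
\begin{proof}
(a) Lemma~\ref{lem:growth}(a) gives a circle of radius between $0.4\rho$ and $0.8\rho$ on which $|H|$ varies by a bounded factor. The maximum principle for $H$ and $1/H$ extends this to its interior. Cauchy's estimates give the rest.

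(b) Scale so that $|W|=1$. For any algebraic function holomorphic on $D(W,A)$,
\[
\sum_{i>k_0+1}|a_i|2^i\le2^{-k_0-1}M(4)\le M(2)/2 ,
\]
so $M(2)=O(\|j_W\|)$. Hence both jets are nonzero. Multiply $h$ and $\hat h$ by positive numbers so that their jets are unit vectors. On some circle of radius between $1$ and $2$ we have $|h|=\Omega(M(1))=\Omega(1)$, whereas $|h-\hat h|=O(\|j_W(h)-j_W(\hat h)\|)$. Now apply Rouch\'e's theorem.

(c) Suppose that there are counterexamples with $A\to\infty$. By (a), $U_i/U_i(x_1)$ tends to $1$ within any bounded multiple of $r$ from $x_1$. Translate and scale so that $\{x_1,x_2\}=\{0,1\}$, and pass to a subsequence. A positive multiple of $g_1-g_2$ then converges locally uniformly to
\[
\kappa_2(z-x_2)^{m_2}-\kappa_1(z-x_1)^{m_1},\qquad m_i\ge2,\quad\kappa_i\ge0,\quad\max_i\kappa_i=1 .
\]
This polynomial is not zero, and by Hurwitz's theorem it has at most one root. So $m_1=m_2=2$ and $\kappa_1=\kappa_2=1$. It then equals $1$ at $x_1$ and $-1$ at $x_2$, a contradiction.
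\end{proof}

A slab has infinitely many Whitney intervals. The next lemma shows that only a few of them matter to any one arc. We call a set of arcs \emph{generic} if no two of them agree on an interval.

\begin{lemma}\label{lem:marks}
Fix $\delta>0$, and consider at most $N$ generic arcs that are regular over $J$. Each arc can mark $O(N^\delta)$ Whitney intervals of $J$, and give each maximal run of unmarked intervals one of $O(1)$ colors, so that $f(x)\ne g(x)$ whenever $x$ is unmarked and has the same color for two arcs $f\neq g$.
\end{lemma}
\begin{proof}
All arcs mark the intervals at the midpoint of $J$. The two halves are treated symmetrically, so consider the left half, and put its left endpoint at $0$. The moduli of the points of $\Sigma(f)$ divide the plane into $O(1)$ annuli. Substitute $z=\zeta^q$, where $q$ is the factorial of the degree bound. On each annulus that meets our half of $J$, the arc $f$ becomes a Laurent series $\sum_jc_j\zeta^j$ with real coefficients.

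Fix $j$ with $|j|\le k_0$, and collect the $O(N)$ values of $c_j$. Choose subsets $Z_0\subset\cdots\subset Z_D$ of them, with $D=O(1/\delta)$, such that $Z_0$ consists of the extreme values, $Z_D$ consists of all values, and each gap of $Z_d$ contains at most $N^{\delta/4}$ points of $Z_{d+1}$. Let $z_d(c)$ be a point of $Z_d$ nearest to $c$. For two values $c,c'$, take the least $d$ such that the closed interval between them meets $Z_d$. Up to a factor of $3$, the difference $|c-c'|$ equals the largest of
\begin{equation}\label{eq:three}
|c-z_d(c)|,\qquad |z_d(c)-z_d(c')|,\qquad |c'-z_d(c')| .
\end{equation}
Given $c$, there are only $O(N^{\delta/2})$ possibilities for the middle quantity.

In an annulus of $f$, the \emph{own terms} of $f$ are the monomials $|c_j-z_d(c_j)|r^j$. Its \emph{shared terms} are the possible middle quantities for $c_j$, multiplied by $r^j$. List the $O(N^\delta)$ radii $r^q$ at which two nonzero terms with different exponents are equal, together with the nonzero moduli of $\Sigma(f)$. The arc marks every Whitney interval that comes within a large constant factor of a listed radius. At an unmarked point $x=r^q$, two nonzero terms with different exponents then differ by as large a constant factor as we wish. The color of $x$ records, for every vector $(d_j)_{|j|\le k_0}$, which of the terms $|c_j-z_{d_j}(c_j)|r^j$ is the largest, or that they all vanish. It is constant along a run.

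Let $x=r^q$ be unmarked and have the same color for $f$ and $g$. For each $j$, multiply the quantities (\ref{eq:three}) for their $j$'th coefficients by $r^j$. The largest own term of $f$ and the largest own term of $g$ have the same exponent, and the middle terms are shared terms of both arcs. Hence the largest of all these terms dominates every term with a different exponent. So one term of the Laurent series of $f-g$ dominates all the others with $|j|\le k_0$.

By Lemma~\ref{lem:growth}(b) and Cauchy's estimates at radii $Cr$ and $r/C$, a term with $|j|>k_0$ has modulus at most $C^{k_0-|j|}M(r)$. Here $C$ is as large as we wish. Since $M(r)>0$, a single term outweighs the rest of the series, and $f(x)\ne g(x)$.
\end{proof}

\subsection{Systems of contacts}\label{sec:sys}

Two arcs \emph{touch over} $J$ if both are regular over $J$ and their difference has at least two zeros in $D(W,2)$, for some Whitney interval $W$ of $J$. Two generic arcs touch over only $O(1)$ of any family of disjoint slabs.

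A \emph{system} with $L$ levels and branching $B$ consists of the following data.
\begin{itemize}
\item Each level $i=1,\ldots,L$ has a finite family of disjoint slabs. For $i>1$, each of them lies inside a Whitney interval of a slab of level $i-1$, its parent. The slabs of level $1$ are the children of a formal root.
\item There are $n\ge1$ generic arcs. Each has a rooted subtree of \emph{active} slabs, over which it is regular, with at most $B$ children per node.
\item A \emph{contact} consists of two arcs and a slab of level $L$ that is active for both and over which they touch. The system has a set $E$ of contacts, no two of which share both an arc and the slab.
\end{itemize}
We write $R=B^L$, so an arc has at most $R$ contacts. Merging consecutive levels of a system gives a system. Our goal is to show that if the arcs have nearly $R$ contacts each, then $n$ is nearly $R^3$ or more. We begin with pseudo-lines.

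\begin{lemma}\label{lem:chains}
Consider a system with at least $nR/\Lambda$ contacts, where $\Lambda\ge2$, each joining one of at most $n$ red arcs to one of at most $n$ blue arcs. Suppose that

(i) the blue arcs are defined on an open interval containing all the slabs, and any two of them meet at most once there, and

(ii) the slab of each contact has a point at which its blue arc is strictly above the blue arcs of all other contacts of its red arc.

\noindent
Then $R^3\le nB^5(L\Lambda\log 2n)^{O(L)}$.
\end{lemma}
\begin{proof}
Put $B'=B/(2L\Lambda)$. We may assume that $B'\ge6$, for otherwise the bound is trivial. Restrict the tree of each red arc to the nodes that lead to contacts. Repeatedly delete any internal node with fewer than $B'$ children, along with its descendants. This loses at most $nR/(2\Lambda)$ contacts, so at least $n/(2\Lambda)$ red arcs remain.

At each remaining node of each red tree, independently, pick a random child from the first third and another from the last third. Keep these two and the children between them. Each red arc retains at least $(B'/3)^L$ contacts, whose blue arcs we call its \emph{partners}. Its \emph{chain} is the upper envelope of its partners. By (i) and (ii), every partner contributes exactly one closed edge to the chain.

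Fix a blue arc $g$ and an abscissa $x$. Consider a contact of $g$ whose slab misses $x$, and let $j$ be the least level at which its ancestor misses $x$. Its edge can contain $x$ only if it is the first or last retained contact of its red arc in that ancestor. This has probability at most $2(6/B')^{L-j}$, and at most $B^{L-j+1}$ contacts of $g$ have a given $j$. The red arcs choose independently. By Chernoff's bound, we may therefore assume that, for every blue $g$ and every point where it meets another blue arc, at most
\[
w=B(L\Lambda\log2n)^{O(L)}
\]
chains have an edge on $g$ containing that point.

Join two blue arcs if they are consecutive on some chain. The resulting graph has at least $nR/(w(L\Lambda)^{O(L)})$ edges. We claim that it has a drawing with $O(w^2n^2)$ crossings. The crossing lemma then completes the proof.

Number the blue arcs $g_1,g_2,\ldots$ from top to bottom at the left end. Give a chain $C$ \emph{status} $0$ at $i$ if $g_i>C$ somewhere, status $1$ if $g_i$ is a partner, and status $2$ otherwise. Draw each chain as a curve through vertical columns $1,2,\ldots$, sorting the curves in column $i$ stably by status. Contract the curves of status $1$ in that column to a vertex $g_i$. The partners appear along a chain in increasing order of index, so this drawing contains our graph.

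Suppose that $C$ has smaller status than $C'$ at $i$. Then $g_i\le C'$ everywhere, and there is a point $y_i$, at which no two blue arcs meet, with $C(y_i)\le g_i(y_i)$ and $C(y_i)<C'(y_i)$. If the order of the statuses is reversed at $j>i$, we obtain $y_j$ symmetrically. Then $g_j(y_i)<g_i(y_i)$ and $g_i(y_j)<g_j(y_j)$, so $y_i<y_j$. Thus the number of crossings of the two curves is at most one more than the number of sign changes of $C-C'$. Each sign change yields a point where an edge of $C$ meets an edge of $C'$ that lies on a different blue arc. There are $O(w^2n^2)$ such events in all.
\end{proof}

\begin{theorem}\label{th:sys}
For each $\eps>0$ there are $L$, $B_0$ and $\theta>0$ such that every system with $L$ levels, branching $B\ge B_0$, and at least $nR^{1-\theta}$ contacts has $n\ge R^{3-\eps}$.
\end{theorem}
\begin{proof}
Call a sequence of systems \emph{full} if $L\to\infty$, $B\ge2$ and $|E|\ge nR^{1-o(1)}$. Let $\kappa$ be the infimum of $\liminf\log n/\log R$ over the full sequences. Since $|E|=O(n^2)$, we have $\kappa\ge1$. If the theorem fails, then $\kappa<3$. Assume this, and by diagonalization fix a full sequence with $n=R^{\kappa+o(1)}$. We pass to subsequences whenever convenient.

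Write $X\lesssim Y$ for $X\le YR^{o(1)}$, and $X\approx Y$ if both directions hold. Note that $B\approx1$ and $\log n\approx1$. Fix a small $\eta>0$ and then a large integer $S$, and put $Q=R^{1/S}$. We refer to level $\lceil sL/S\rceil$ as \emph{stage} $s$. Thus $n\approx Q^{\kappa S}$ and $|E|\approx nQ^S$. An arc has $\lesssim Q^s$ active slabs at stage $s$, and $\lesssim Q^{S-s}$ contacts in each of them.

In every contact, call one arc red and the other blue. An estimate holds for \emph{typical} contacts if it fails for an $o(1)$ fraction of $E$, for a suitable choice of the $o(1)$ terms in its exponents.

\head{Tubes.}
For a contact $e$ and a stage $1\le s<S$, let $J_s$ be its ancestor slab at that stage. Let $W_s$ be the Whitney interval of $J_s$ containing the next ancestor. The difference $h_e$ of the red and blue arcs of $e$ has at least two zeros in $D(W_s,1)$. Also, $D(W_{s+1},2)\subset D(W_s,1)$.

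Cover the nonzero jets by $O(1)$ open simplicial cones, narrow enough for Lemma~\ref{lem:local}(b). For a fixed $W$ and a fixed cone, the condition that $j_W(f)-j_W(g)$ lie in the cone is a dominance relation. Range trees cover it by bicliques so that each arc is in $\log^{O(1)}n$ of them. Assign each contact, at each stage $s$, to one such biclique for $W_s$.

A \emph{tube} of stage $s$ is the set of contacts with given assignments at stages $1,\ldots,s$. Tubes are nested. An arc, together with one of its slabs of stage $s$, occurs in $\lesssim1$ tubes of that stage. By Lemma~\ref{lem:local}(b), every red arc of a tube touches every blue arc of it over $J_s$.

We claim that the tube $T$ of a typical contact at stage $s$ satisfies
\begin{equation}\label{eq:tube}
\#\text{red arcs}\approx\#\text{blue arcs}\approx Q^{\kappa(S-s)},\qquad|T|\approx Q^{(\kappa+1)(S-s)} .
\end{equation}
The numbers of arcs in all the tubes add up to $\lesssim nQ^s$, and an arc has $\lesssim Q^{S-s}$ contacts in a tube. By Markov's inequality, both numbers of arcs are typically $\approx a_T:=|T|/Q^{S-s}$. Such tubes, with the levels below $J_s$, form full sequences themselves. Hence $a_T\gtrsim Q^{\kappa(S-s)}$.

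For the reverse inequality, suppose that a constant fraction of the contacts lie in such tubes with $a_T\ge Q^{\kappa(S-s)}R^{2\gamma}$, for a fixed small $\gamma>0$. Sample the arcs with probability $\pi=Q^{-\kappa(S-s)}R^{-\gamma}$. In each of these tubes we can match $\approx\pi a_T$ sampled red arcs to sampled blue arcs. After removing conflicts, we have $\gtrsim\pi nQ^s$ contacts at stage $s$ on $\approx\pi n\approx Q^{\kappa s}R^{-\gamma}$ arcs. This is a full sequence that contradicts the definition of $\kappa$, and (\ref{eq:tube}) follows.

\head{Classes.}
We use Matou\v sek's partition theorem~\cite{Mat} in the linearized parameter space. For a constant $c>0$ and any $M\le n$, it divides the arcs into $O(M)$ \emph{classes} of size $\Theta(n/M)$, so that any semi-algebraic set of a given constant complexity splits $O(M^{1-c})$ classes. We take $M=Q^{7/c}$, and consider only stages between $S/3$ and $2S/3$.

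Let $f$ be the red arc of a contact. The blue arcs of its tube at stage $s$ lie in the set of arcs $g$, regular over $J_s$, for which $j_{W_s}(f-g)$ lies in the assigned cone. This set is semi-algebraic, and its members touch $f$ over $J_s$. Any arc touches $f$ over $O(1)$ slabs of stage $s$, so typically the set contains $\lesssim n/Q^s$ of our arcs. For large $S$ it therefore contains no entire class, and it meets only $O(M^{1-c})$ classes.

A \emph{cell} consists of the contacts of a tube whose blue arcs lie in one class. Let $p_s$ be the fraction of the tube of a contact, at stage $s$, that its cell occupies. Three applications of Markov's inequality show that typically
\begin{equation}\label{eq:cell}
p_s\gtrsim M^{c-1},\qquad p_{s+1}\gtrsim p_s,\qquad
\#\text{blue arcs in the cell}\approx p_sQ^{\kappa(S-s)} .
\end{equation}
The first uses the number of classes that meet the tube. For the second, the classes with $p_{s+1}<R^{-\gamma}p_s$ occupy at most an $R^{-\gamma}$ fraction of any tube of stage $s+1$. The third is proved as for tubes.

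Let $z_s$ be the number of zeros of $h_e$ in $D(W_s,2)$. It is bounded and nonincreasing in $s$, whereas $p_s$ essentially increases and stays between $1/M$ and $1$. So, if $S$ is large enough, every typical contact has a stage $s$ with
\begin{equation}\label{eq:stable}
z_s=z_{s+3}\qquad\text{and}\qquad p_{s+2}\le Q^\eta p_s .
\end{equation}
Fix $s$, $p$, and a set $E'$ of $\approx|E|$ typical contacts that satisfy (\ref{eq:stable}) with $p_s\approx p$.

\head{Making the blue arcs pseudo-lines.}
Sample the arcs with probability $\rho=Q^{-\kappa(S-s-2)}/p<1$. By (\ref{eq:cell}) and $\kappa<3$, the number of sampled arcs in a class is
\[
\approx\rho n/M\approx Q^{\kappa(s+2)}/(pM)\lesssim Q^{\kappa s-1}.
\]
Within each class and each slab of stage $s$, take a maximal matching of sampled active arcs that touch over the slab. For each class these matchings form a system, which has too few arcs to belong to a full sequence. So, for some fixed $\gamma>0$, each class has at most $R^{-\gamma}(\rho n/M)Q^s$ matched pairs.

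Say that a contact of $E'$ \emph{survives} if its blue arc is sampled and is unmatched in $J_s$. There are $\approx\rho nQ^S$ survivors. No two blue arcs of survivors in a cell of stage $s$ touch over $J_s$.

A cell of stage $s+2$ that meets $E'$ has $\lesssim Q^\eta$ sampled blue arcs, by (\ref{eq:cell}), (\ref{eq:stable}) and Chernoff's bound. So the number of such cells with survivors is
\[
\gtrsim\rho nQ^{s+2-\eta}\approx Q^{(\kappa+1)(s+2)-\eta}/p .
\]
By (\ref{eq:tube}) and (\ref{eq:cell}), only $\lesssim Q^{(\kappa+1)(s+1)}/p$ cells of stage $s+1$ meet $E'$. Hence one of them has survivors in $\gtrsim Q^{\kappa+1-\eta}$ tubes of stage $s+2$. It has $\lesssim Q^{\kappa+\eta}$ sampled blue arcs.

Sample the red arcs of the tube containing this cell with probability $Q^{-\kappa(S-s-2)}$. We obtain $\approx Q^\kappa$ red arcs, and each of the above tubes of stage $s+2$ contains one of them with probability $\gtrsim1$. In each tube that does, pair such a red arc with the blue arc of a survivor from our cell. After removing conflicts, we have a system on the levels between stages $s+1$ and $s+2$. It has $\lesssim Q^{\kappa+\eta}$ arcs and $\gtrsim Q^{\kappa+1-\eta}$ contacts, and its value of $R$ is $\approx Q$.

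\head{The contradiction.}
The difference of two blue arcs of the new system has at most one zero in $D(W_s,2)$. So condition (i) of Lemma~\ref{lem:chains} holds.

Let $(f,g)$ be a new contact, and compare it with a survivor in its tube. By Lemma~\ref{lem:local}(b), $f-g$ has at least $z_{s+3}\ge2$ zeros in $D(W_{s+2},2)$ and at most $z_s$ zeros in $D(W_s,1)$. By (\ref{eq:stable}), these are the same zeros. Divide $f-g$ by the monic polynomial with these roots. The quotient has a constant sign on $W_s$. Keeping half of the contacts, and reflecting if necessary, we may assume that this sign is always positive.

Assign to each contact the midpoint of its interval $W_{s+2}$. If two contacts of a red arc have their points at distance $r$, then their intervals $W_{s+2}$ have length at most $r/A$, because they lie in disjoint slabs. Moreover, $r\le|W_{s+1}|\le|W_s|/A$. Thus Lemma~\ref{lem:local}(c) gives condition (ii).

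Merge the levels of the new system into $L_0$ nearly equal groups, and apply Lemma~\ref{lem:chains} with $\Lambda\lesssim Q^{2\eta}$. It gives
\[
3\le\kappa+5/L_0+O(L_0\eta).
\]
Choosing $L_0$ large and then $\eta$ small contradicts $\kappa<3$.
\end{proof}

\subsection{Large sets of pieces have simple subsets}\label{sec:simple}

From now on $K$ is a large power of two, and $\tO(\cdot)$ hides a constant power of $\log K$.

\begin{proposition}\label{pr:simple}
Fix $G$, and let $K$ be sufficiently large. Consider a list of $n\le K^G$ arcs and at most $K^G$ disjoint slabs. Let $X$ be a set of at least $K^8n^{4/3}$ pairs $(f,I)$, where the arc $f$ is defined on the slab $I$. Then there is a subset $X'$ of size $|X|/\tO(1)$ for which one of the following holds.

(a) For all $(f,I),(g,I)\in X'$, the difference $f-g$ does not change sign on $I$.

(b) For all $(f,I),(g,I)\in X'$, the difference $h=f-g$ is analytic on the closure of $I$, and $|I|^2\sup_I|h''|\le K^{-3}\sup_I|h|$.
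\end{proposition}
\begin{proof}
We may assume that the arcs are generic. Indeed, we can add small generic constants to them and let these constants tend to zero. There are finitely many choices for $X'$, and both conclusions pass to the limit.

By dyadic pigeonholing we retain $n'$ arcs with exactly $y$ pairs each, where $n'y\ge|X|/\tO(1)$. In particular, $K^7n^{1/3}\le y\le K^G$. Take $L$ and $\theta$ from Theorem~\ref{th:sys} for $\eps=1/G$, and put $B=\lfloor(y/K^5)^{1/L}\rfloor$ and $R=B^L$. Then $R^{3-\eps}>n$.

Build a balanced binary tree on the slabs, and identify each node with the convex hull of its slabs. We use the following grouping step with a parameter $B^*\le y^*$. Suppose that each arc has at most $y^*$ chosen nodes, all at a common depth, with $n'y^*/\tO(1)$ in total. For each arc, take the maximal nodes that contain between $1$ and $B^*$ of its chosen nodes. There are $\tO(y^*/B^*)$ of these, since each one other than the root has a parent containing more than $B^*$. Discarding those that contain fewer than $B^*/\tO(1)$ loses at most half of the chosen nodes. Keep the remaining ones at the most popular depth.

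Apply this step once with $B^*=K^5$ to obtain level $L$. Then apply it $L-1$ times with $B^*=B$ to obtain levels $L-1,\ldots,1$. Keep at most $B$ of the $\tO(B)$ nodes of level $1$ of each arc, and discard the $O(1)$ of them over which it is not regular. A fraction $1/\tO(1)$ of $X$ remains.

In each slab of levels $1,\ldots,L$, apply Lemma~\ref{lem:marks} to its active arcs, with $\delta$ so small that an arc has at most $\min(B,K)^{1/2}$ marks. For each arc, discard the children that contain an endpoint of a marked interval. Also discard the pairs $(f,I)$ for which $I$ lies in a marked interval $W$ of its parent and $|I|>K^{-4}|W|$. These deletions affect a negligible fraction of what remains. Every remaining child lies either in a marked interval or in an unmarked run, from which it gets a color.

Suppose that half of the remaining pairs have a colored node on their path. Then a constant fraction of them have one at the same level and of the same color, and they satisfy (a).

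Otherwise, keep the pairs with no colored node. Their trees meet the requirements of a system. In each slab of level $L$, take a maximal matching of touching active arcs. By Theorem~\ref{th:sys} there are fewer than $n'R^{1-\theta}$ matched pairs in all. Discarding the descendants of the matched arcs thus loses a negligible fraction. Let $X'$ be the rest.

If $(f,I),(g,I)\in X'$ and $I\subset W$, then $h=f-g$ has at most one zero in $D(W,2)$. Write $h=PU$, with $\deg P\le1$ and $U$ zero-free. We have $h''=2P'U'+PU''$ and $|P'||I|\le2\sup_I|P|$. Lemma~\ref{lem:local}(a) now gives $|I|^2\sup_I|h''|=O(|I|/|W|)\sup_I|h|$, which implies (b).
\end{proof}

\subsection{Covering the undecided pairs}\label{sec:cover}

Consider two semi-algebraic families of objects, red and blue, and a semi-algebraic relation between them. We give each object one extra real parameter, its \emph{index}, which has no geometric meaning. Let $\mu$ and $\nu$ be the uniform distributions on finite sets of red and blue objects with distinct indices.

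A \emph{cover} consists of partitions of the two parameter spaces into semi-algebraic parts, and a list of products $U_i\times V_i$ of unions of parts. We require the relation to be constant on every product of two parts that is not contained in a listed product. This concerns all parameter values, not only those in the input. For a fixed $\tau>4/3$, the \emph{cost} of the cover is
\[
\sum_i\max\{\mu(U_i),\nu(V_i)\}^\tau .
\]
We first treat arcs. A blue arc $g$ \emph{hits} a red arc $f$ if $f(x)\le g(x)$ for some $x$ in both domains.

\begin{theorem}\label{th:cover}
For all $\tau>4/3$ and $\xi>0$ there are constants $C$ and $n_0$ with the following property. Whenever $\mu$ and $\nu$ are each supported on at least $n_0$ arcs, the hitting relation has a cover of description complexity at most $C$ and cost at most $\xi$.
\end{theorem}

The proof occupies the rest of this subsection. We choose $K$ to be a large constant, and $n_0$ much larger.

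\head{Pieces and rows.}
A \emph{piece} is an arc together with a closed subinterval of its domain, possibly a point. Outside that interval a red piece has value $+\infty$, and a blue piece has value $-\infty$. All our sets of pieces are semi-algebraic. Their complexity, and their number of pieces per arc, are bounded in terms of $K$.

The \emph{mass} of such a set is the expected number of its pieces that belong to a random arc, drawn from $\mu$ or $\nu$. Since $n_0$ is large, individual arcs have negligible mass, and thresholds on the index can split a set in any proportion. We ignore the rounding involved. A \emph{subproblem} consists of sets $\U,\V$ of red and blue pieces, and powers of two $a,b$ that bound their masses.

A set of red pieces is \emph{sorted} if it is partitioned into a sequence of \emph{rows}, each of mass at most $a/K$, such that for $f$ in an earlier row than $f'$
\begin{equation}\label{eq:sorted}
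\text{there are no $x<y$ with $f(x)>f'(x)$ and $f(y)<f'(y)$.}
\end{equation}
This holds, in particular, if the interval of $f$ lies weakly to the left of that of $f'$. Nothing is required within a row. By merging consecutive rows, we may assume that a sorted set of mass $\tO(a)$ has $\tO(K)$ rows.

\begin{lemma}\label{lem:step}
Let $\U$ be sorted and have mass $\tO(a)$, and let $\V$ have mass at most $b$. Each blue piece can be cut into consecutive subpieces, one per row, so that it hits a red piece exactly when the subpiece for that row does. There are $\tO(K^2)$ subproblems, each formed by red pieces of one row and blue subpieces for that row, with the following properties.

(a) A red piece is in $\tO(1)$ of them, and a blue subpiece is in one.

(b) For a red piece and a blue piece that do not give rise to a pair in any subproblem, hitting is determined by their membership in boundedly many semi-algebraic sets.

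(c) The bounds $a_j,b_j$ of the subproblems satisfy
\[
a/K^2\le a_j\le a/K,\qquad b/K\le b_j\le b,\qquad\sum_j(a_jb_j)^{2/3}=\tO\big((ab)^{2/3}\big).
\]
\end{lemma}
\begin{proof}
Fix a blue piece $g$, and let $H(f)$ be the compact set where $f\le g$. Ignore the pieces $f$ for which it is empty. Let $c_0$ be the left endpoint of $g$. Let $c_i$ be the supremum of $c_{i-1}$ and of the numbers $\min(H(f)\cap[c_{i-1},\infty))$, over $f$ in row $i$.

These minima exist, because $\max H(f')\ge c_i$ for every $f'$ in a row later than $i$. Indeed, by induction $x=\max H(f')\ge c_{i-1}$. If $x<c_i$, then some $f$ in row $i$ has its minimum at a point $y>x$. Then $x\notin H(f)$ and $y\notin H(f')$, contrary to (\ref{eq:sorted}). So the intervals $[c_{i-1},c_i]$ give the required subpieces, and they depend semi-algebraically on $g$.

For each row, order the original blue pieces partially by inclusion of the sets of pieces of the row that they hit. Break ties lexicographically, by index and interval.

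Two blue pieces $g,g'$ are incomparable for only $O(1)$ rows. To see this, choose red pieces $f_1,f_2,\ldots$ from these rows in order, hit alternately only by $g$ and only by $g'$. Let $x_j$ be a point where $f_j$ is hit. Then $f_j(x_j)<f_{j+1}(x_j)$ and $f_{j+1}(x_{j+1})<f_j(x_{j+1})$, so $x_j<x_{j+1}$ by (\ref{eq:sorted}). The strict order of $g$ and $g'$ alternates at $x_1,x_2,\ldots$, which can happen only $O(1)$ times.

Fix a row. Let $p(g)$ be the mass of the blue pieces that are at least $g$ in its order, and $d(g)$ the mass of those incomparable with $g$. Let $\lambda(f)$ be the mass of the blue pieces that hit $f$. If $g$ hits $f$, then $\lambda(f)\ge p(g)$. If it does not, then $\lambda(f)\le p(g)+d(g)$. So these numbers decide the pair unless
\begin{equation}\label{eq:window}
p(g)\le\lambda(f)\le p(g)+d(g).
\end{equation}
An $\eps$-approximation of $\V$ of bounded size provides semi-algebraic step functions $\hat p,\hat d,\hat\lambda$ within $b/K$ of $p,d,\lambda$. Group the blue pieces by the least $D=2^jb/K$, $j\ge0$, that is at least $\hat d(g)$, and by $\lfloor\hat p(g)/D\rfloor$. There are $O(K)$ groups.

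A group has mass $O(D)$. Indeed, among its pieces of positive mass take a minimal one $g$, and a maximal one $g^*$ above $g$. The members incomparable with one of these two have mass $O(D)$. The others lie between them, and have mass at most $p(g)-p(g^*)=O(D)$.

For each group, form a subproblem from its subpieces and from the red pieces of the row with $\hat\lambda$ in a suitable window of length $O(D)$. The window is chosen to include all pairs that satisfy (\ref{eq:window}). This gives (a) and (b). The red masses sum to $\tO(a)$. The squares of the blue masses sum to at most a constant times
\[
\sum_{\rm rows}\int_\V\big(d(g)+b/K\big)=\tO(b^2).
\]
Both estimates remain true when we round the masses up to powers of two that are at least $a/K^2$ and $b/K$, respectively. H\"older's inequality,
$\sum(a_jb_j)^{2/3}\le(\sum a_j)^{2/3}(\sum b_j^2)^{1/3}$, gives (c).
\end{proof}

\head{The initial subproblems.}
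Put
\[
G_1=\frac{13}{\tau-4/3},\qquad G_2=2G_1+5,\qquad G_3=\frac{G_2+3}{\tau-4/3}.
\]
The set on which two arcs agree has $O(1)$ boundary points. We can therefore divide the $x$-axis into $O(K^{G_2})$ intervals so that, in each, the difference of two random red arcs changes sign with probability at most $K^{-G_2}$, and likewise for blue arcs. Restricting all the arcs to the closure of one interval gives a subproblem of generation $0$, with $a=b=1$.

A subproblem with $\max(a,b)\le K^{-G_3}$ is \emph{final}. In every other one, we try to sort the side with the larger bound and apply Lemma~\ref{lem:step}. We describe this for $a\ge b$; the other case follows by reflecting in the $x$-axis and exchanging colors.

By part (c) of the lemma, the ratio $a/b$ stays between $K^{-2}$ and $K^2$, and $ab$ drops by a factor of at least $K$ in each generation. So there are $O(1)$ generations, each with $K^{O(1)}$ subproblems. We maintain the invariant that, for every arc, all but finitely many abscissas lie in $\tO(1)$ of its pieces in the current generation.

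\head{Sorting the pieces.}
For the whole generation, choose a grid of $K^{O(1)}$ abscissas so that the endpoints of pieces in each open grid cell have total mass at most $K^{-G_3-1}$. Build a balanced binary tree over the bounded cells. Split each red piece into $O(\log K)$ \emph{long} pieces, whose intervals are closures of nodes, and at most two \emph{short} ones. A short piece is a grid point, or lies in a closed cell and has an endpoint in its interior.

The short pieces of a subproblem are sorted from left to right. Those of one cell form a row, and those at a grid point can be split arbitrarily.

A \emph{stack} consists of the long pieces of one subproblem that have a given interval $[u,v]$. We consider the following partial orders on it. In the first, $f\preceq f'$ means that $f\le f'$ on $[u,v]$. In the others, it means that $(f-f')/w_\lambda$ is nondecreasing, where
\[
w_\lambda(x)=1+\lambda\,\frac{x-u}{v-u},\qquad\lambda\in\{0,K^{-3},2K^{-3},\ldots,1\}.
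\]
Ties are broken by index. In each of these orders, $f\preceq f'$ implies (\ref{eq:sorted}).

A chain of $K$ \emph{barrier} pieces in such an order defines $K+1$ disjoint order intervals: before the first barrier, between consecutive barriers, and after the last. We intersect these with what is left of the stack, and trim each to mass at most $a/K$ by a threshold on the index. By transitivity, the result is sorted.

We repeatedly remove a sorted set of this form that holds at least a $1/\Gamma$ fraction of the remaining mass of the stack. Here $\Gamma=\tO(1)$ is specified below, separately for each generation. If the remaining mass drops to at most $a/K$, we stop and regard the remainder as one more sorted set, with a single row. If the process gets stuck earlier, we call the stack \emph{bad}. A subproblem with a bad stack is declared \emph{bad} and is not processed further.

In any other subproblem, every stack has been divided into $\tO(1)$ sorted sets. Concatenate the $i$'th sets of the stacks at one depth of the tree, from left to right. This divides all the red pieces into $\tO(1)$ sorted sets. We apply Lemma~\ref{lem:step} to each of them with $\V$, and obtain subproblems of the next generation. Part (a) of the lemma preserves the invariant.

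\begin{lemma}\label{lem:bad}
For a suitable $\Gamma=\tO(1)$, no subproblem with $a\ge K^{-G_1}$ is bad, and each generation has $\tO(K^{12}a^{-4/3})$ bad subproblems with larger bound $a$.
\end{lemma}
\begin{proof}
We begin with an observation. Suppose that two independent random members of a set of pieces are incomparable, in one of our orders, with probability $O(K^{-3})$. Then $K$ random members form a chain with probability $1-O(1/K)$, and nearly all members are comparable with all of them. Considering the gaps between the barriers in a linear extension, we find a chain for which half of the set lies in order intervals that each hold a $\Theta(1/K)$ fraction of it.

The remainder of a bad stack has mass $\ell$ with $a/K<\ell\le a$. If $a\ge K^{-G_1}$, two of its members are incomparable in the first order with probability at most $K^{-G_2}/\ell^2\le K^{-3}$. The observation then yields a sorted set of mass $\Omega(\ell)$, a contradiction.

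Now suppose that there are at least $K^{12}a^{-4/3}$ bad stacks of one color at one depth, in subproblems with larger bound $a$. Draw $m=K^4/a$ arcs independently from the distribution of that color. By Chernoff's bound, we may assume the following.
\begin{itemize}
\item Each remainder, of mass $\ell$, has between $\ell m/2\ge K^3/2$ and $2\ell m$ sampled pieces.
\item If an order interval in a remainder, defined by sampled barriers, contains $s\ge K$ sampled pieces, then it has mass at least $s/(2m)$.
\end{itemize}
Only $K^{O(1)}$ sets are involved, since an interval depends on at most two barriers.

Let $X$ be the set of pairs consisting of a sampled arc and a slab that occur in the remainders. By the invariant, each pair occurs in $\tO(1)$ remainders. Hence $|X|\ge K^{15}a^{-4/3}/\tO(1)\ge K^8m^{4/3}$, and Proposition~\ref{pr:simple} applies. In some remainder, the sampled pieces that belong to $X'$ form a set $Y$ of size $\ell m/\tO(1)$.

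In case (a) of the proposition, $Y$ is a chain in the first order. In case (b), scale the interval to $[0,1]$, and let $h$ be a difference of two members of $Y$. Then
\[
w_\lambda^2\cdot(h/w_\lambda)'=h'(0)-\lambda h(0)+O(K^{-3})\big(|h(0)|+|h'(0)|\big).
\]
So $h/w_\lambda$ is monotone for all but an $O(K^{-3})$ fraction of the values of $\lambda$. In either case the observation applies to $Y$, in some order. By the second sampling property, the resulting intervals have total mass $\Omega(|Y|/m)=\ell/\tO(1)$, even after trimming. For a large enough $\Gamma$, the stack was therefore not bad. Summing over the $O(\log K)$ depths proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:cover}]
For each final or bad subproblem, list the product of the sets of arcs that have pieces in it. By Lemma~\ref{lem:step}(b), hitting is decided outside these products by boundedly many semi-algebraic tests on the individual arcs. So the list, with the partitions induced by these tests and sets, is a cover whose complexity is bounded in terms of $K$.

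By Lemma~\ref{lem:bad}, the bad subproblems cost
\[
\tO\big(K^{12-G_1(\tau-4/3)}\big)=\tO(1/K).
\]
By Lemma~\ref{lem:step}(c), the final subproblems satisfy $\sum(ab)^{2/3}=\tO(K^{G_2})$. Their two bounds differ by a factor of at most $K^2$, so they cost
\[
\tO\big(K^{G_2+4/3-G_3(\tau-4/3)}\big)=\tO(1/K).
\]
The total is below $\xi$ when $K$ is large.
\end{proof}

\subsection{The overall algorithm}\label{sec:alg}

Cylindrical decomposition~\cite{BPR} expresses a compact planar object as a union of $O(1)$ closed pseudo-trapezoids, each lying between two arcs with a common domain. Some of these may degenerate to arcs, vertical segments or points. The arcs depend semi-algebraically on the object.

By the intermediate value theorem, two pseudo-trapezoids intersect if and only if the upper arc of each hits the lower arc of the other. So the relation in Theorem~\ref{th:main} is a Boolean combination of $O(1)$ hitting relations. By overlaying their covers, we see that it has a cover of bounded complexity and cost at most $1/4$.

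Such a cover is easy to find. Compute $\eps'$-approximations of constant size for the two input sets, with respect to semi-algebraic sets of that complexity. This takes deterministic linear time~\cite{Mat95}. For a small enough constant $\eps'$, there is a cover of cost at most $1/3$ for the approximations, and any such cover costs at most $1/2$ for the input. Up to finitely many choices of format, a cover is given by $O(1)$ real coefficients, and its validity is a first-order condition on them. We can therefore find one in constant time.

We now recurse on each listed product. If one side has fewer than $n_0$ objects, we instead test all the pairs. The products may overlap, so we must make sure that each pair is reported only once.

Call all pairs \emph{live} at the root. At a node, pass each live pair to the first listed product that contains it. The live pairs that belong to no listed product are settled at the node.

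The \emph{type} of an object at a node is the sequence of parts that contain it, in the covers along the path to that node, inclusive. A subproblem shrinks by a factor of at least $2^{1/\tau}$, so the path has length $O(\log n)$. Types are thus determined by the signs of $O(\log n)$ polynomials of bounded degree in a fixed number of variables, and there are only $\log^{O(1)}n$ of them~\cite{BPR}. Whether a pair is live, whether it is settled, and, if it is settled, whether it belongs to the relation, all depend only on its two types. We keep a table of the live pairs of types, and output one biclique for each settled pair of types that belongs to the relation.

A node whose larger side has $n_v$ objects takes $n_v\log^{O(1)}n$ time. The sum of $n_v^\tau$ over its children is at most $n_v^\tau/2$, so $\sum_vn_v\le2n^\tau$. Since $\tau>4/3$ was arbitrary, this proves Theorem~\ref{th:main}. $\Box$

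\head{Remark.}
For collections of sizes $m\ge n$, we divide the larger one into groups of size $n$ and obtain the bound $O^*(mn^{1/3})$. For a single collection, we can restrict attention to pairs with increasing indices, since comparing two numbers is an intersection test.

\section{Applications}\label{sec:app}

A \emph{growing object} is a semi-algebraic family of compact sets $o(r)\subset\reals^2$, $r\ge0$, of constant complexity, with $o(r)\subseteq o(r')$ for $r\le r'$. The critical value of a pair is the least $r$ at which its two sets intersect. As in~\cite{KS}, we assume that this minimum is attained whenever the sets ever meet. The graph $G(r)$ consists of the pairs with critical value at most $r$.

Examples include the additive and multiplicative expansions of disks, ellipses and segments considered in~\cite{KS}. Taking Minkowski sums with a disk of radius $r/2$ makes the critical values the Euclidean distances between arbitrary compact objects.

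\subsection{Generalized distance selection}

The pairs with critical value in $(\alpha,\beta]$ are those that intersect at $\beta$ but not at $\alpha$, so Theorem~\ref{th:main} applies to them. To exclude the value $\beta$, we run the algorithm symbolically just below $\beta$. This is possible because each of its tests is semi-algebraic and involves $O(1)$ input objects.

From the resulting partition we can count the pairs in an interval and sample uniformly from them. We maintain an open interval containing the desired critical value, and split it at the value of a random pair. After $O(\log n)$ expected rounds the desired value is found.

\begin{theorem}\label{th:sel}
The $k$'th smallest critical value of $n$ growing planar objects can be computed, for any $k$, in $O^*(n^{4/3})$ expected time.
\end{theorem}

\subsection{Reverse shortest paths and bottleneck matchings}

The same search can be guided by an arbitrary decision procedure of cost $D(n)$. It then finds the threshold of any monotone property of $G(r)$ in $O^*(n^{4/3}+D(n))$ expected time.

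Given a biclique partition of $G(r)$, breadth-first search takes time linear in its size, since each biclique needs to be scanned only once in each direction. A maximum bipartite matching can be found in time almost linear in that size, as shown by Cabello, Cheng, Cheong and Knauer~\cite{CCCK}. We obtain:

\begin{theorem}
For $n$ growing planar objects, the unweighted reverse shortest path problem and the bipartite bottleneck matching problem can be solved in $O^*(n^{4/3})$ expected time.
\end{theorem}

\subsection{Off-line range searching}

A point is a compact object. Membership in a semi-algebraic range is a Boolean combination of conditions $P\ge0$, each of which becomes an intersection test after clipping to a box around the input points. Summing the weights of the points in each biclique gives:

\begin{corollary}
Given $n$ points in the plane with weights in a commutative semigroup, and $n$ semi-algebraic ranges of constant complexity, the total weights of all the ranges can be computed in $O^*(n^{4/3})$ time.
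\end{corollary}

\subsection{Problems with a fast decision procedure}

Suppose that the decision procedure takes $D(n)\ge n$ time and accesses $r$ only by comparing it with critical values. We use two known results.

First, given an interval that contains the optimum $r^*$ and at most $\ell$ critical values, the bifurcation procedure of~\cite{BFKKS,KS} finds $r^*$ in $O^*(\ell^{1/2}D(n))$ time.

Second, Chan and Huang~\cite[Section 2.2]{CH} show how to find such an interval, with $\ell\log^{O(1)}n$ values, with high probability. It suffices to locate $r^*$ among the critical values of polylogarithmically many pairs of random subsets, whose sizes $m_1\ge m_2$ satisfy $m_1m_2=O^*(n^2/\ell)$.

By the remark in Section~\ref{sec:alg}, each of these searches takes
\[
O^*\big(m_1m_2^{1/3}+D(n)\big)=O^*\big(n^{4/3}/\ell^{1/3}+D(n)\big)
\]
expected time. Choosing $\ell=\max\{1,(n^{4/3}/D(n))^{6/5}\}$ yields:

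\begin{theorem}
An optimization problem on $n$ growing planar objects, with a decision procedure as above, can be solved in $O^*(n^{4/5}D(n)^{2/5}+D(n))$ expected time, whatever the number of degrees of freedom of the objects. For a near-linear decision procedure, the bound is $O^*(n^{6/5})$.
\end{theorem}

\head{Remark.}
Our arguments are planar, and they do not improve the exponent $4/3$ for points. The natural analogue of Theorem~\ref{th:main} in $\reals^d$ would have the exponent $2d/(d+1)$. We leave it open.

\end{document}
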